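\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{probs}[thm]{Problems}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\vp}{\varepsilon}
\newcommand{\db}{\bar d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sz}{Sz}

\begin{document}

\title{Reflexivity of Banach spaces has no test spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

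\begin{abstract}
We prove that there are a non reflexive Banach space $V$ of James type and a separable reflexive Banach space $Z$ with the following property: every metric space which embeds bi-Lipschitzly into both $\ell_1$ and $V$ embeds bi-Lipschitzly into $Z$, with a distortion depending only on the two given distortions. It follows that no family of metric spaces, countable or not, is a family of test spaces for reflexivity, even among separable Banach spaces. This answers two questions of Motakis and Schlumprecht.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}\label{S:1}

The subject of this paper is the question whether reflexivity can be expressed by forbidding metric spaces. The \emph{distortion} of an injective map $f$ between metric spaces is $\Lip(f)\Lip(f^{-1})$. Following Ostrovskii (see \cite{Os2}), we call metric spaces $(M_i)_{i\in I}$ a \emph{family of test spaces} for a property if a Banach space fails that property precisely when all the $M_i$ embed into it with a common bound on the distortions. For super reflexivity several such families are known: the finite binary trees (Bourgain \cite{Bo}), the infinite binary tree alone (Baudier \cite{Ba}), and the diamond graphs (Johnson and Schechtman \cite{JS}). Outside of local theory, Baudier, Kalton and Lancien \cite{BKL} proved that among separable reflexive spaces the countably branching trees are test spaces for the condition $\max(\Sz(X),\Sz(X^*))\le\omega$ on the Szlenk indices.

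For reflexivity itself only substitutes have been found. Ostrovskii \cite{Os1} characterized it by embeddings which have to be bi-Lipschitz only on a prescribed set of pairs. Recent results of this kind for other properties are in \cite{BLP}. Proch\'azka \cite{Pr} gave a characterization which involves renormings and distortions below $2$. Motakis and Schlumprecht \cite{MS} characterized reflexivity by maps on the Schreier families which satisfy a lower estimate for one metric and an upper estimate for another. At the end of \cite{MS} they asked whether reflexivity of separable spaces has a family of test spaces, and whether it has a countable one.

An example of Ribe \cite{Ri} shows that the uniformly discrete subsets of $\ell_1$ embed uniformly into a separable reflexive space, so test spaces could not all be uniformly discrete. But no separable reflexive space contains bi-Lipschitz copies of all the weighted trees of \cite{MS}, and these are also subsets of $\ell_1$. We show that it suffices to intersect $\ell_1$, in the metric sense, with one more space. This space $V$ is separable and non reflexive. It is one of the interpolation spaces studied by Pisier and Xu \cite{PX}, and is defined in Section \ref{S:2}.

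\begin{thmA}
There is a separable reflexive Banach space $Z$, and for every $D\ge1$ there is a $D'\ge1$, so that every metric space which embeds into both $\ell_1$ and $V$ with distortion at most $D$ embeds into $Z$ with distortion at most $D'$.
\end{thmA}

A family which embeds uniformly into each separable non reflexive space therefore embeds uniformly into $Z$. Thus both questions have a negative answer.

\begin{thmB}
There is no family of test spaces for reflexivity, of any cardinality. This remains true if only separable Banach spaces are tested.
\end{thmB}

The proof of Theorem A has two parts. In Sections \ref{S:2} and \ref{S:3} we show that, for given $D$, all bounded metric spaces in question embed uniformly into a single subset of $Y=\ell_1\oplus V\oplus\ell_2$, and that this subset is \emph{admissible} in the sense of Definition \ref{D:adm}. Sections \ref{S:4} to \ref{S:8} are devoted to the following result.

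\begin{thmC}
Every admissible subset of $Y$ embeds bi-Lipschitzly into a separable reflexive Banach space.
\end{thmC}

By the factorization theorem of Davis, Figiel, Johnson and Pe\l czy\'nski \cite{DFJP}, we need an embedding whose difference quotients form a relatively weakly compact set. Block sequences behave differently in $\ell_1$ and in $V$. This confines the velocities of curves at a point of an admissible set, almost everywhere, to a finite dimensional space. We separate points by localized functionals which asymptotically vanish on these spaces. Then we perturb the functionals so that their local Lipschitz constants tend to zero at \emph{every} point, which gives the weak compactness.

Several ideas come from earlier work. Lemma \ref{L:ramsey} is the interlacing argument of Raynaud \cite{Ra} and Kalton \cite{Ka}. Tangent fields of sets, and the construction of Lipschitz functions from open sets which curves meet in small length, are due to Alberti, Cs\"ornyei and Preiss \cite{ACP}; see \cite{DES} for tangent fields in Hilbert space. Flattening Lipschitz functions near compact unrectifiable sets is a main tool in \cite{Bate} and \cite{AGPP}. Proposition \ref{P:Gdelta} is an infinite dimensional relative of a theorem announced by M\'ath\'e (see \cite{DM}) on purely unrectifiable sets in $\R^n$. We do not use these results, and prove the versions we need.

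All Banach spaces are real, and balls $B(x,r)$ are open. A \emph{curve} is a Lipschitz map on a compact interval. We put $\Lip(f,x)=\inf_{r>0}\Lip(f|_{B(x,r)})$, $\sup\emptyset=0$ and $\dist(x,\emptyset)=\infty$.

\section{A space of James type}\label{S:2}

For $x\in c_{00}$ let $S(x)=\sum_ix(i)$ and $\|x\|_s=\max_{m\le n}|\sum_{i=m}^nx(i)|$, and put
$$E(t,x)=\inf\{\|b\|_1:b\in c_{00},\ \|x-b\|_s\le t\},\qquad \|x\|^2=\int_0^\infty E(t,x)\,dt.$$
The function $E(t,\cdot)$ is convex and even, and $E(ct,cx)=cE(t,x)$ for $c>0$. Moreover, $(\|x\|_s-t)^+\le E(t,x)\le\|x\|_1$, and $E(t,x)=0$ for $t\ge\|x\|_s$. Thus $\|\cdot\|$ is a norm, and
\begin{equation}\label{E:2.1}
\tfrac12\|x\|_s^2\le\|x\|^2\le\|x\|_1\|x\|_s.
\end{equation}
Let $V$ be the completion of $(c_{00},\|\cdot\|)$. Both $S$ and $\|\cdot\|_s$ extend continuously to $V$. For $j\in\N$ and $x\in V$ we put
$$|x|_j=\inf_{b\in c_{00}}\big(2^{-j}\|b\|_1+2^j\|x-b\|_s\big).$$
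In each of $\ell_1$, $V$ and $\ell_2$ we denote by $(e_i)$ the unit vectors and by $P_n$ the projection onto the first $n$ coordinates. We put $P_0=0$ and $R_n=I-P_n$.

\begin{lem}\label{L:V}
The sequence $(e_i)$ is a bimonotone basis of $V$, isometrically equivalent to each of its subsequences. If $(x_j)$ is a finite block sequence, then
\begin{equation}\label{E:2.2}
\sum\|x_j\|^2\le\Big\|\sum x_j\Big\|^2,
\end{equation}
and if in addition $S(x_j)=0$ for all $j$, then
\begin{equation}\label{E:2.3}
\Big\|\sum x_j\Big\|^2\le8\sum\|x_j\|^2.
\end{equation}
The norm of $V$ is equivalent to $(\sum_j|x|_j^2)^{1/2}$.
\end{lem}

\begin{proof}
An operator which is a contraction for $\|\cdot\|_1$ and for $\|\cdot\|_s$ is a contraction on $V$. This applies to interval projections and to the maps $e_i\mapsto e_{\pi(i)}$ with $\pi$ nondecreasing, and gives the first claim. Restricting a competitor $b$ to the ranges of the $x_j$ shows that $\sum E(t,x_j)\le E(t,\sum x_j)$, which yields \eqref{E:2.2}.

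Assume that $S(x_j)=0$ and $\|x_j-b_j\|_s\le t$, where $b_j$ is supported in the range of $x_j$. Then $|S(b_j)|\le\min(t,\|b_j\|_1)$. Let $b_j'=b_j-S(b_j)e_{\max\supp x_j}$. We have $\|b_j'\|_1\le2\|b_j\|_1$, $S(x_j-b_j')=0$ and $\|x_j-b_j'\|_s\le2t$. An interval cuts at most two of the ranges, so $E(4t,\sum x_j)\le2\sum E(t,x_j)$. This yields \eqref{E:2.3}.

For $x\in c_{00}$ the function $E(\cdot,x)$ is convex, bounded and eventually zero. Hence $E(t,x)=\int_0^\infty(f(s)-t)^+ds$ for $t>0$, with some nonincreasing $f\ge0$. Then $2\|x\|^2=\int f^2$, and
$$K(u):=\inf_{t>0}\big(E(t,x)+ut\big)=\int_0^uf.$$
By Hardy's inequality, $\int f^2\le\int(K(u)/u)^2du\le4\int f^2$. The function $K$ is concave, $K(u)=u\|x\|_s$ for $u\le1$, and $|x|_j=2^{-j}K(4^j)$. The last claim follows.
\end{proof}

Since $S\in V^*$ and $S(e_i)=1$, the basis is not shrinking, and $V$ is not reflexive. By \eqref{E:2.2} the basis is boundedly complete, so $V$ has the Radon--Nikod\'ym property. We also note that $\|x\|_2\le\sqrt2\|x\|$.

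For the rest of this section we fix $M\subset B_V$ and a map $\phi:M\to\ell_1$ with
\begin{equation}\label{E:2.4}
\|x-y\|\le\|\phi(x)-\phi(y)\|_1\le D\|x-y\|\quad\text{for }x,y\in M.
\end{equation}

\begin{lem}\label{L:ramsey}
There is an infinite set $\LL\subset\N$ with the following property. Let $u\in V$, $a\in\R^k$ and $\delta>0$, and assume that
\begin{equation}\label{E:2.5}
\dist\Big(u+\sum_{i=1}^ka_ie_{t_i},M\Big)<\delta
\end{equation}
holds for tuples $t_1<\dots<t_k$ in $\LL$ with arbitrarily large $t_1$. Then $\|\sum a_ie_i\|\le4D(\|a\|_2+\delta)$.
\end{lem}

\begin{proof}
By approximation it suffices to treat a countable dense set of data $(u,a,\delta)$. Ramsey's theorem and a diagonalization give $\LL$ so that, for each of these data, \eqref{E:2.5} holds for all or for none of the tuples in some tail of $\LL$. Under our assumption it holds for all of them. Let $x_{\bar t}\in M$ witness \eqref{E:2.5}, and put $z_{\bar t}=\phi(x_{\bar t})$.

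We take limits along a free ultrafilter on $\LL$. Define recursively $z_{t_1,\dots,t_{i-1}}=w^*\text{-}\lim_{t_i}z_{t_1,\dots,t_i}$. In $\ell_1$ we have $\lim\|w+w_n\|_1=\|w\|_1+\lim\|w_n\|_1$ whenever $(w_n)$ is bounded with weak$^*$ limit $0$. Hence the iterated limit of $\|z_{\bar s}-z_{\bar t}\|_1$ in the order $s_1,t_1,\dots,s_k,t_k$ and the one in the order $s_1,\dots,s_k,t_1,\dots,t_k$ are both equal to
$$2\sum_{i=1}^k\lim_{t_1}\cdots\lim_{t_i}\|z_{t_1,\dots,t_i}-z_{t_1,\dots,t_{i-1}}\|_1.$$
By \eqref{E:2.1} and \eqref{E:2.3} the first is at most $D(4\|a\|_2+2\delta)$. The second is at least $\|\sum a_ie_i\|-2\delta$.
\end{proof}

The next proposition says that a Hilbert space valued Lipschitz map accounts for all the non compactness of $M$.

\begin{prop}\label{P:H}
There are an absolute constant $C_0$ and a $C_0$-Lipschitz map $H:V\to\ell_2$, with $H\ge0$ and $H(0)=0$, so that for all $n\in\N$ and $\delta>0$ the set $\{x\in M:\|R_nH(x)\|\le\delta\}$ contains a finite $C_0D\delta$-net.
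\end{prop}

\begin{proof}
Write $\LL=\{l_1<l_2<\cdots\}$, $l_0=0$ and $\Pi_j=P_{l_j}-P_{l_{j-1}}$. By Lemma \ref{L:V} the map
$$H(x)=(\|\Pi_1x\|,|x|_1,\|\Pi_2x\|,|x|_2,\dots)$$
is Lipschitz. In this proof $\lesssim$ hides absolute constants.

Let $x\in M$ with $\|R_nH(x)\|\le\delta$. The operator $Ty=\sum_{j>n}S(\Pi_jy)e_{l_j}$ is a contraction on $\ell_1$ and on $V$. By \eqref{E:2.1} and \eqref{E:2.3},
$$\|Tx\|_2\lesssim\delta\quad\text{and}\quad\|R_{l_n}x-Tx\|\lesssim\delta.$$
Since $|x|_{n+1}\le\delta$, there is a $b\in c_{00}$ with $\|b\|_1\le\beta:=2^{n+2}\delta$ and $\|x-b\|_s\le2^{-n}\delta$. Then $|x-b|_j\le2^{j-n}\delta$ for $j\le n$, and $|x-b|_j\le|x|_j+2^{n+2-j}\delta$ for $j>n$. Thus $\|Tx-Tb\|\le\|x-b\|\lesssim\delta$.

Split the support of $Tb$ into successive groups, each of which is a singleton or carries $\ell_1$-mass at most $\delta^2/\beta$. This can be done with at most $k$ groups, where $k$ depends only on $n$. Let $c$ be obtained from $Tb$ by moving the sum over each group to the last point of the group. Then $\|Tb-c\|_1\le2\beta$ and $\|Tb-c\|_s\le2\delta^2/\beta$, so $\|Tb-c\|\le2\delta$ by \eqref{E:2.1}. We have found $t_1<\dots<t_k$ in $\LL$ and $a\in\R^k$ with
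$$\Big\|x-P_{l_n}x-\sum_{i=1}^ka_ie_{t_i}\Big\|\lesssim\delta\quad\text{and}\quad\|a\|_2\lesssim\delta.$$

Any sequence of such points $x$ has a subsequence along which $P_{l_n}x$ and $a$ converge and, for some $k_0$, the $t_i$ are constant for $i\le k_0$ and tend to infinity for $i>k_0$. Let $u$ be the limit of $P_{l_n}x+\sum_{i\le k_0}a_ie_{t_i}$. Lemma \ref{L:ramsey}, applied to $u$ and the remaining coefficients, gives $\limsup\|x-u\|\lesssim D\delta$ along the subsequence. So, for a suitable $C_0$, every $C_0D\delta$-separated subset of our set is finite.
\end{proof}

\section{A universal admissible set}\label{S:3}

Let $Y=\ell_1\oplus V\oplus\ell_2$, with the maximum norm. We write $y=(y^0,y^1,h(y))$ and $h(y)=(h_N(y))_{N\in\N}$. The projections $P_n$ and $R_n$ act on all three summands at once, and blocks in $Y$ are taken with respect to them. Since $Y$ has the Radon--Nikod\'ym property, curves in $Y$ are differentiable almost everywhere.

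\begin{defin}\label{D:adm}
A nonempty, closed and bounded set $U\subset Y$, on which $h\ge0$, is called \emph{admissible} if there are $C\ge1$, numbers $\tau_n>0$, linear contractions $Q_n$ on $Y$ which tend to $0$ pointwise, and compact sets $K_n\subset Y$, so that for all $n\in\N$ and $x,y\in U$
\begin{align}
&\|x-y\|\le C\big(\|x^i-y^i\|+\|Q_n(x-y)\|\big)\quad\text{for }i=0,1,\text{ if }\|x-y\|<\tau_n,\label{E:A1}\\
&\dist(x,K_n)\le C\|R_nh(x)\|.\label{E:A2}
\end{align}
\end{defin}

\begin{prop}\label{P:univ}
For every $D\ge1$ there is an admissible set $U_D$ into which all bounded subsets of $V$ which embed into $\ell_1$ with distortion at most $D$ embed with uniformly bounded distortion.
\end{prop}

\begin{proof}
Here $\lesssim$ hides constants depending only on $D$. It suffices to consider sets $M$ with $0\in M\subset B_V$, each with a map $\phi$ satisfying \eqref{E:2.4} and $\phi(0)=0$. With $H$ from Proposition \ref{P:H}, put $\hat M=\{(\phi(x),x,H(x)):x\in M\}$. Then
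\begin{equation}\label{E:3.3}
\|z-z'\|\lesssim\|z^i-(z')^i\|\quad\text{for }z,z'\in\hat M\text{ and }i=0,1.
\end{equation}
Fix a countable dense set $Y_0\subset Y$. For given $n$ we take the union of the nets of Proposition \ref{P:H} for the dyadic numbers $\delta\in[2^{-n},2C_0]$, and approximate the corresponding points of $\hat M$ from $Y_0$. This gives a finite set $p_n=p_n(M)\subset Y_0$ with
\begin{equation}\label{E:3.4}
\begin{aligned}
&\dist(z,p_n)\lesssim\|R_nh(z)\|+2^{-n}&&\text{for }z\in\hat M,\\
&\dist(w,\hat M)\le2^{-n}&&\text{for }w\in p_n.
\end{aligned}
\end{equation}
Let $\cT$ be the countable set of nonempty finite sequences of finite subsets of $Y_0$. We enumerate $\cT$ and so identify $\ell_2(\cT)$ with $\ell_2$. The map
$$\iota_M(z)=\Big(z^0,z^1,\sum_{n=1}^\infty\big(h_n(z)+2^{-n}\big)e_{(p_1,\dots,p_n)}\Big)$$
is an isometry of $\hat M$ into $Y$. Let $U_D$ be the closure of $\bigcup_M\iota_M(\hat M)$. It is bounded. Let $Q_n$ be the projection of $Y$ onto the coordinates of $\ell_2(\cT)$ which are indexed by sequences of length greater than $n$, and let $\tau_n=2^{-n}$. It suffices to verify \eqref{E:A1} and \eqref{E:A2} before taking the closure. Note that for $x=\iota_M(z)$ we have $\|R_mh(z)\|+2^{-m}\le3\|Q_mx\|$.

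Let $x=\iota_M(z)$ and $y=\iota_{M'}(z')$ with $\|x-y\|<2^{-n}$. Then the sequences $(p_j(M))$ and $(p_j(M'))$ agree up to $n$. Suppose that they agree up to $m\ge n$, and put $b_m=\|Q_mx\|+\|Q_my\|$. By \eqref{E:3.4}, $\dist(z',\hat M)\lesssim b_m$. So \eqref{E:3.3} yields
$$\|x-y\|\le\|z-z'\|+b_m\lesssim\|x^i-y^i\|+b_m.$$
If there is a largest such $m$, then $Q_mx$ and $Q_my$ have disjoint supports, and $b_m\le2\|Q_n(x-y)\|$. Otherwise we let $m\to\infty$. This proves \eqref{E:A1}.

For \eqref{E:A2} let $x=\iota_M(z)$, and let $m$ be the largest number for which $(p_1,\dots,p_m)$ is among the first $n$ elements of $\cT$. Then $\|Q_mx\|\le\|R_nh(x)\|$, and hence $\dist(z,p_m)\lesssim\|R_nh(x)\|$. For fixed $n$ only finitely many sets $p_m$ occur here. If there is no such $m$, then $\|R_nh(x)\|\ge\frac12$, and hence $\|z\|\lesssim\|R_nh(x)\|$. So we can take for $K_n$ the product of a finite subset of $\ell_1\oplus V$ and a closed ball of $P_n\ell_2$.
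\end{proof}

\section{Smooth functions and an averaging argument}\label{S:4}

We call a real function $f$ on an open subset of $Y$ \emph{smooth} if it is locally Lipschitz and G\^ateaux differentiable, and $x\mapsto Df(x)v$ is locally Lipschitz for each finitely supported $v$. Then $x\mapsto Df(x)v$ is continuous for all $v\in Y$. Products and locally finite sums of smooth functions are smooth. A \emph{tolerance} on an open set is a positive function which is locally bounded away from $0$. For a continuous seminorm $p$ we say that $f$ is \emph{$p$-Lipschitz} if $|f(x)-f(y)|\le p(x-y)$. By McShane's formula such functions extend from any subset to all of $Y$.

We recall two standard constructions (cf.\ \cite{BL}).

\emph{Mollification.} Let $(y_i)$ enumerate the normalized unit vectors of the three summands. Let $\nu$ be the distribution of $\sum2^{-i}\xi_iy_i$, where the $\xi_i$ are independent, with a common even $C^\infty$ density supported in $[-1,1]$. For Lipschitz $f$ and $r>0$ put $f_r(y)=\int f(y+rz)\,d\nu(z)$. Differentiating the density of $\xi_i$ shows that the derivative of $f_r$ in direction $y_i$ exists and is Lipschitz. Hence $f_r$ is smooth. We have $|f_r-f|\le r\Lip(f)$, and $f_r$ is $p$-Lipschitz if $f$ is. If $f$ is affine on $B(y,r)$, then $f_r(y)=f(y)$.

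\emph{Gluing.} Suppose that to each point of an open set $G$ we assign a ball in $G$ centered at it. We can select a sequence $(B_l)$ of these balls and smooth Lipschitz functions $0\le b_l\le1$, supported in $B_l$, so that the interiors of the sets $\{b_l=1\}$ cover $G$. Then $\chi_l=b_l\prod_{i<l}(1-b_i)$ is a locally finite partition of unity on $G$. Let $g_l:B_l\to\R$ satisfy $\sum_l\Lip(\chi_l)\sup|g_l|\le\vp$, and put $g=\sum\chi_lg_l$. Near each point of $G$ we have
\begin{equation}\label{E:glue}
\Big|g(x)-g(y)-\sum_l\chi_l(x)\big(g_l(x)-g_l(y)\big)\Big|\le\vp\|x-y\|.
\end{equation}
If the balls, and then the $g_l$, are small enough, $|g|$ is below any prescribed tolerance.

\begin{defin}\label{D:red}
Let $f$ be smooth on an open set $O$, with $\|Df\|\le1$, and let $W\subset O$. Let $p$ be an equivalent norm on $Y$ with $p\le\lambda\|\cdot\|$.

We call $f$ \emph{$(p,\lambda)$-reducible on $W$} if each point of $W$ lies in a ball $B\subset O$ with the following property: for every $\eta>0$ there is a $\lambda$-Lipschitz $g:B\to[-\eta,\eta]$ so that $f-g$ is locally $p$-Lipschitz on a neighborhood of $W\cap B$.

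Let $G$ be open, $W\subset G\subset O$, and let $\eta$ be a tolerance on $G$. A \emph{correction of $f$ within $(G,\eta)$} is a pair $(g,G')$, where $G'$ is open, $W\subset G'\subset G$, and
\begin{enumerate}
\item[(i)] $g:Y\to\R$ is $(2\lambda+1)$-Lipschitz, $g=0$ off $G$, and $|g|\le\eta$ on $G$,
\item[(ii)] $g$ is smooth on $G'$, and $|D(f-g)(x)v|\le2p(v)$ for $x\in G'$ and $v\in Y$.
\end{enumerate}
\end{defin}

\begin{lem}\label{L:corr}
If $f$ is $(p,\lambda)$-reducible on $W$, then it has a correction within every $(G,\eta)$.
\end{lem}

\begin{proof}
The property of the balls in Definition \ref{D:red} passes to smaller balls. So we may assume that $G$ is a union of such balls, and that $\eta\le\dist(\cdot,Y\setminus G)$. Choose $\vp\in(0,1]$ with $2\vp\|\cdot\|\le p$. By gluing we obtain a locally $(\lambda+\vp)$-Lipschitz function $g_0$ on $G$, with $|g_0|\le\eta/2$, so that $F=f-g_0$ is locally $(p+\vp\|\cdot\|)$-Lipschitz on an open set $G'$ with $W\subset G'\subset G$.

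Next we extend $F$ from small balls $B_l\subset G'$, mollify the extensions to get functions $F_l$, and glue the differences $F_l-F$. The function $\tilde F=\sum\chi_lF_l$ is smooth on $G'$. By \eqref{E:glue} we can arrange that $|D\tilde F(x)v|\le2p(v)$ and $|\tilde F-F|\le\min(\eta/2,\dist(\cdot,Y\setminus G'))$.

Put $g=f-\tilde F$ on $G'$, $g=g_0$ on $G\setminus G'$, and $g=0$ off $G$. A continuous function on $Y$ which is locally $c$-Lipschitz on an open set and $c$-Lipschitz on its complement is $c$-Lipschitz. Applying this to $g_0$, extended by zero, and then to $g$, we obtain (i).
\end{proof}

The derivative of a correction is not small. The main point of this section is that, after averaging, it becomes small along all curves simultaneously.

\begin{prop}\label{P:aver}
For $n\in\N$ let $f_n$ be $(p_n,\lambda)$-reducible on $W_n\subset O_n$, and let $\eta_n$ be a tolerance on $O_n$. Then there are corrections $(g_n,G_n)$ of $f_n$ within $(O_n,\eta_n)$ so that for every curve $\gamma$ in $Y$
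$$\lim_{n\to\infty}1_{G_n}(\gamma(t))\,Dg_n(\gamma(t))\gamma'(t)=0\quad\text{for almost all }t.$$
\end{prop}

\begin{proof}
Put $\Lambda=2\lambda+1$ and fix $n$. Starting with $G^0=O_n$, we choose recursively corrections $(g^j,G^j)$ of $f_n$ within $(G^{j-1},\eta^j)$. For $v\in P_nY$ with $\|v\|\le1$, and $\delta\in(0,1]$, let $T_0=0$ and
$$T_j(x)=\Big(\sum_{i=1}^jDg^i(x)v-j\Lambda\delta\Big)^+\quad\text{for }x\in G^j.$$
These functions are bounded and locally Lipschitz, uniformly in $v$ and $\delta$. Therefore we can choose the tolerance $\eta^j\le\eta_n$ so that for all $v$ and $\delta$
\begin{equation}\label{E:4.2}
\eta^j(x)\big(T_{j-1}(x)+\Lip(T_{j-1},x)\big)\le1\quad\text{for }x\in G^{j-1}.
\end{equation}

Let $\gamma:[0,1]\to Y$ be a curve with $\|\gamma'-v\|\le\delta$ almost everywhere. Put $\Omega_j=\gamma^{-1}(G^j)$, $u=g^j\circ\gamma$ and $\tau=T_{j-1}\circ\gamma$. On $\Omega_j$ we have $Dg^j(\gamma)v-\Lambda\delta\le u'$, and hence $T_j\circ\gamma\le|\tau+u'|$. By \eqref{E:4.2}, $|\tau u|\le1$ and $|\tau'u|\le2$ on $\Omega_{j-1}$, while $u=0$ off $\Omega_{j-1}$. Integrating by parts on the components of $\Omega_{j-1}$ we get $\int_{\Omega_{j-1}}\tau u'\le4$. Since $|u'|\le2\Lambda$,
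$$\int_{\Omega_j}(T_j\circ\gamma)^2\le\int_{\Omega_{j-1}}(T_{j-1}\circ\gamma)^2+8+4\Lambda^2.$$
Let $m\ge2^{n+1}(8+4\Lambda^2)$, $g_n=\frac1m\sum_{j=1}^mg^j$ and $G_n=G^m$. This is a correction within $(O_n,\eta_n)$. We sum the last inequality over $j$, and apply the result also to $-v$ and the reversed curve. This gives
\begin{equation}\label{E:4.3}
\int_{\gamma^{-1}(G_n)}\Big[\big(|Dg_n(\gamma(t))v|-\Lambda\delta\big)^+\Big]^2dt\le2^{-n}.
\end{equation}

Now let $\gamma$ be any curve. After cutting and reparametrizing, it is a $\frac12$-Lipschitz map on $[0,1]$. Fix $\delta\in(0,1]$. The points of differentiability of $\gamma$ are covered by countably many closed sets $E$, on each of which $t\mapsto\gamma(t)-tv$ is $\delta$-Lipschitz for some finitely supported $v\in B_Y$. By affine interpolation $\gamma|_E$ extends to a curve to which \eqref{E:4.3} applies for all large $n$. Thus, almost everywhere on $E$,
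$$\limsup_n1_{G_n}(\gamma)|Dg_n(\gamma)v|\le\Lambda\delta\quad\text{and}\quad\|\gamma'-v\|\le\delta.$$
So $\limsup_n1_{G_n}(\gamma)|Dg_n(\gamma)\gamma'|\le2\Lambda\delta$ almost everywhere, and $\delta$ was arbitrary.
\end{proof}

\section{The tangent directions of an admissible set}\label{S:5}

From now on $U$ is an admissible set, and $C$, $\tau_n$, $Q_n$ and $K_n$ are as in Definition \ref{D:adm}.

\begin{defin}
A \emph{field} is a function $s:U\times Y\to[0,\infty)$ for which each $s(x,\cdot)$ is a seminorm bounded by $\|\cdot\|$, and each $s(\cdot,v)$ is lower semicontinuous. A sequence of fields $(s_n)$ is \emph{negligible} if for every curve $\gamma$ in $Y$ we have $s_n(\gamma(t),\gamma'(t))\to0$ for almost all $t\in\gamma^{-1}(U)$.
\end{defin}

\begin{prop}\label{P:tan}
There are $k\in\N$, $\kappa\in(0,1)$, and a negligible sequence of continuous fields $q_n$, with $q_n(x,v)=q_n(x,P_nv)$, so that $q=\limsup_nq_n$ has the following property. For no $x\in U$ is there a normalized block sequence $(v_j)_{j=1}^k$ in $Y$ with $q(x,v_j)\le\kappa$ for all $j$.
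\end{prop}

\begin{proof}
For $n\in\N$ and $i=0,1$ let $p_{n,i}(v)=C(\|v^i\|+\|Q_nv\|)+\|v\|/n$. Put $\lambda=2C+2$ and $\Lambda=2\lambda+1$. Every $\psi\in B_{Y^*}$ is $(p_{n,i},\lambda)$-reducible on $U$. Indeed, if $B$ is a ball of diameter less than $\tau_n$, then by \eqref{E:A1} $\psi|_{U\cap B}$ has a $p_{n,i}$-Lipschitz extension $\tilde\psi$. We take for $g$ the truncation of $\psi-\tilde\psi$ to $[-\eta,\eta]$.

Choose finite sets $\Psi_n\subset B_{Y^*}$ with $\|v\|\le2\max_{\psi\in\Psi_n}|\psi(v)|$ on $P_nY$. We apply Proposition \ref{P:aver} to an enumeration of the triples $(n,i,\psi)$ with $\psi\in\Psi_n$, and define
$$q_n(x,v)=\Lambda^{-1}\max\big\{|Dg_{n,i,\psi}(x)P_nv|:i=0,1,\ \psi\in\Psi_n\big\}.$$
These fields are continuous and negligible, and $\|P_nv\|\le2\Lambda q_n(x,v)+4p_{n,i}(P_nv)$. Letting $n\to\infty$ we obtain, with $C_1=2\Lambda$,
\begin{equation}\label{E:5.1}
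\|v\|\le C_1\big(\|v^i\|+q(x,v)\big)\quad\text{for }x\in U,\ v\in Y\text{ and }i=0,1.
\end{equation}

Let $\kappa=1/(4C_1^2)$, and let $(v_j)_{j=1}^{2l}$ be a normalized block sequence with $q(x,v_j)\le\kappa$. By \eqref{E:5.1}, $\|v_j^0\|_1\ge1/(2C_1)$. Choose $w_j=a_jv_{2j-1}+b_jv_{2j}$ with $|a_j|+|b_j|=1$ and $S(w_j^1)=0$, and put $w=\sum_{j=1}^lw_j$. By \eqref{E:5.1} and \eqref{E:2.3},
$$\frac l{2C_1}\le\|w^0\|_1\le\|w\|\le C_1\big(\sqrt{8l}+\kappa l\big).$$
Hence $l\le128C_1^4$, which provides $k$.
\end{proof}

We fix $k$, $\kappa$ and $(q_n)$. For $0\le m\le m'$ let $U(m,m')$ be the set of all $x\in U$ for which there is a unit vector $v\in(P_{m'}-P_m)Y$ with $q_n(x,v)\le\kappa$ for all $n\ge m'$. These sets are closed, they increase with $m'$, and $U(m,m)=\emptyset$.

For $x\in U$ put $m_0(x)=0$, and let $m_{i+1}(x)$ be the least $m'$ with $x\in U(m_i(x),m')$, as long as there is one. By Proposition \ref{P:tan} this process stops after some number $l<k$ of steps. We write
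$$\sigma(x)=(m_1(x),\dots,m_l(x))\quad\text{and}\quad m(x)=m_l(x).$$
Since the process has stopped,
\begin{equation}\label{E:5.2}
q(x,v)\ge\kappa\|v\|\quad\text{whenever }P_{m(x)}v=0,
\end{equation}
and consequently
\begin{equation}\label{E:5.3}
\|v\|\le\frac2\kappa\big(\|P_{m(x)}v\|+q(x,v)\big)\quad\text{for all }v\in Y.
\end{equation}

\section{Metrics associated to a $G_\delta$-set}\label{S:6}

In this section we pass from a bound along curves to a bound on a neighborhood. Of the two conditions on $U$ we only use \eqref{E:A2}.

\begin{prop}\label{P:Gdelta}
Let $W\subset U$ be a $G_\delta$-set and let $f:Y\to\R$ be $1$-Lipschitz. Assume that for every curve $\gamma$ in $Y$ we have $|(f\circ\gamma)'|\le\frac14\|\gamma'\|$ almost everywhere on $\gamma^{-1}(W)$. Then for every $\eta>0$ there is a $1$-Lipschitz $\tilde f:Y\to\R$, with $|f-\tilde f|\le\eta$, which is locally $\frac14$-Lipschitz on a neighborhood of $W$.
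\end{prop}

For an open set $G\supset W$ and a curve $\gamma$ put
$$\ell_G(\gamma)=\int\big(1-\tfrac341_G(\gamma(t))\big)\|\gamma'(t)\|\,dt.$$
Let $d_G(x,y)$ be the infimum of $\ell_G(\gamma)$ over all curves from $x$ to $y$, and let $\db=\sup_Gd_G$. These are metrics on $Y$ which lie between $\frac14\|x-y\|$ and $\|x-y\|$, and $d_G$ increases when $G$ decreases. Before proving Proposition \ref{P:Gdelta} we need two lemmas.

\begin{lem}\label{L:unif}
For every $\eta>0$ there is an open set $G\supset W$ with $\db\le d_G+\eta$ on $Y\times Y$.
\end{lem}

\begin{proof}
Let $\vp\in(0,\frac14)$, $m\in\N$ and $\beta\in(0,1)$, to be specified at the end. Using a finite net of $K_N$ we find open sets $G_N\supset W$ with $\db\le d_{G_N}+\beta$ on $K_N\times K_N$. The function $n(y)=\min\{N\in\N:\|R_Nh(y)\|<\beta\}$ is upper semicontinuous. Therefore
$$G=\{y\in Y:\dist(y,U)<\beta\text{ and }y\in G_N\text{ for all }N\le n(y)\}$$
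is open, and it contains $W$. On arcs which avoid $G$, $\ell_G$ is the length and dominates $\db$. So it is enough to estimate $\db(x,y)$ for $x,y\in\overline G$.

Take a curve $\gamma$ from $x$ to $y$ with $\ell_G(\gamma)\le d_G(x,y)+\vp$. We can parametrize it as a $1$-Lipschitz map on $[0,T]$, where $T=4(\diam U+3)$. The map $u(t)=(|h_N(\gamma(t))|)_N\in\ell_2$ is also $1$-Lipschitz. Let $u_i$ be its piecewise affine interpolation on the partition of $[0,T]$ into $m^i$ equal intervals. The differences $u_{i+1}'-u_i'$ are orthogonal in $L_2([0,T],\ell_2)$, and the squares of their norms add up to at most $T$. Hence $\int\|u_{i+1}'-u_i'\|\le T/m$ for some $i<m^2$. For the intervals $J$ of the $i$-th partition put $\omega_J=\sup_J\|u-u_i\|$. Then $\omega_J\le|J|/m+\int_J\|u_{i+1}'-u_i'\|$, and thus
\begin{equation}\label{E:6.1}
\sum_J\omega_J\le2T/m.
\end{equation}

Fix $J=[a,b]$ and let $J^\circ=[a+\vp|J|,b-\vp|J|]$. Let $N$ be the minimum of $n(\gamma(t))$ on $J^\circ$, attained at $t_0$. For $t\in J$ we have, coordinatewise, $0\le u_i(t)\le u(a)+u(b)\le u_i(t_0)/\vp$. It follows that $\|R_Nu(t)\|\le2(\omega_J+\beta)/\vp$ on $J$. By \eqref{E:A2},
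$$\dist(\gamma(t),K_N)\le4C(\omega_J+\beta)/\vp\quad\text{if }t\in J\text{ and }\gamma(t)\in\overline G.$$
By the minimality of $N$ we have $\gamma(J^\circ)\cap G\subset G_N$, so $\ell_{G_N}\le\ell_G$ on the subarcs of $\gamma|_{J^\circ}$. Suppose that $\gamma(J^\circ)$ meets $\overline G$, and let $t_1\le t_2$ be the first and last time in $J^\circ$ at which it does. The choice of $G_N$ gives
$$\db(\gamma(t_1),\gamma(t_2))\le\ell_G(\gamma|_{[t_1,t_2]})+17C(\omega_J+\beta)/\vp.$$
On the rest of $J^\circ$ the curve avoids $G$. So in any case
$$\db(\gamma(a),\gamma(b))\le\ell_G(\gamma|_J)+2\vp|J|+17C(\omega_J+\beta)/\vp.$$
Summing over $J$ and using \eqref{E:6.1} we obtain
$$\db(x,y)\le d_G(x,y)+\vp+2\vp T+\frac{17C}\vp\Big(\frac{2T}m+m^{m^2}\beta\Big).$$
It remains to choose first $\vp$, then $m$, and then $\beta$.
\end{proof}

By a \emph{chain} from $x$ to $y$ we mean a finite sequence $x=z_0,\dots,z_m=y$ in which each step $(z,z')=(z_{i-1},z_i)$ has $z\ne z'$ and is labeled \emph{straight} or \emph{deep}. The \emph{length} of a step is $\|z-z'\|$. Its \emph{weight} is $\|z-z'\|$ if it is straight, and $\db(z,z')$ if it is deep.

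\begin{lem}\label{L:chain}
Let $O\supset W$ be open, $b(z)=\min(1,\dist(z,Y\setminus O))$, $x\ne y$ and $\vp>0$. Then there is a chain from $x$ to $y$, of total weight at most $(1+\vp)\db(x,y)$, whose deep steps satisfy $\|z-z'\|\le\vp b(z)$.
\end{lem}

\begin{proof}
Let $0<\tau<\min(1,\vp/2)$. For $l\ge0$, Lemma \ref{L:unif} gives $G^l$ with $\db\le d_{G^l}+\tau^22^{-l}$. The set
$$G=\{z\in O:z\in G^l\text{ whenever }b(z)\le2^{1-l}\}$$
is open and contains $W$. Let $\gamma$ be a unit speed curve from $x$ to $y$ with $\ell_G(\gamma)\le\db(x,y)+\tau$. Choose $\beta>0$ so that $\{t:0<b(\gamma(t))<\beta\}$ has measure at most $\tau$.

We cut $\gamma$ successively into arcs. Suppose that we have arrived at time $t$. If $b(\gamma(t))<\beta$, we make a straight step to the next time at which $b(\gamma)=\beta$, or to the end of the curve. Otherwise we choose $l$ with $2^{-l-1}<b(\gamma(t))\le2^{-l}$ and make a deep step to time $t+\tau2^{-l}$. If the curve ends before that time, we finish with a straight step instead. Deep arcs have length at least $\tau\beta$, so the process terminates. Trivial steps are deleted.

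Deep steps satisfy $\|z-z'\|\le2\tau b(z)$. On a deep arc $b\le2^{1-l}$, hence $\ell_{G^l}\le\ell_G$ on it. So the weight of the step exceeds $\ell_G$ of the arc by at most $\tau$ times the length of the arc. The weights of the straight steps exceed $\ell_G$ of their arcs by at most $2\tau$ in total. The total weight is therefore at most $(1+4\tau)(\db(x,y)+\tau)+2\tau$, and we take $\tau$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Gdelta}]
We first show that $|f(x)-f(y)|\le\db(x,y)$ for $x\ne y$. Write $W=\bigcap_nO_n$ with $O_n$ open. Let $\vp\in(0,1)$, and choose $\vp_n\in(0,\frac1{10})$ with $\prod(1+\vp_n)\le1+\vp$. The first chain from $x$ to $y$ is given by Lemma \ref{L:chain} for $O_1$ and $\vp_1$. The $n$-th chain is obtained from the preceding one by keeping the straight steps, and replacing each deep step by a chain given by Lemma \ref{L:chain} for $O_n$ and $\vp_n$. All these chains have weight at most $(1+\vp)\db(x,y)$.

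The total length of the descendants of a step increases from one chain to the next. For a deep step $(z,z')$ of the $n$-th chain it is bounded by four times their weight, and hence by
\begin{equation}\label{E:6.2}
8\|z-z'\|\le8\vp_n\min\big(1,\dist(z,Y\setminus O_n)\big).
\end{equation}
We give each step a parameter interval whose length is the limit of these total lengths. In this way the chains define successively finer partitions of one interval $[0,T]$. The map which sends the partition points to the vertices is $1$-Lipschitz. We extend it affinely to the intervals of the straight steps and then, using \eqref{E:6.2}, by continuity to a $1$-Lipschitz curve $\gamma$ on $[0,T]$.

Let $E$ be the complement of the union of the straight intervals. A point of $E$ lies in a deep interval of every chain, so $\gamma(E)\subset\bigcap_nO_n=W$ by \eqref{E:6.2}. Let $a_n$ and $b_n$ be the total lengths of the straight and of the deep steps of the $n$-th chain. Then $a_n+b_n\to T$ and $a_n\to T-|E|$. By the assumption on $f$,
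$$|f(x)-f(y)|\le T-|E|+\tfrac14|E|=\lim_n\big(a_n+\tfrac14b_n\big)\le(1+\vp)\db(x,y).$$

Now let $G$ be given by Lemma \ref{L:unif}, and put $\tilde f(x)=\inf_y\big(f(y)+d_G(x,y)\big)$. Then $f-\eta\le\tilde f\le f$, and $\tilde f$ is $1$-Lipschitz for $d_G$. On a ball contained in $G$ we have $d_G(x,y)=\frac14\|x-y\|$, which finishes the proof.
\end{proof}

\section{Flattening argument}\label{S:7}

We now combine the last three sections. Derivatives which tend to zero along curves are turned into local Lipschitz constants which tend to zero at every point.

\begin{prop}\label{P:flat}
Let $(I_j)$ be a sequence of disjoint countable sets. For $\alpha\in\bigcup I_j$ let $f_\alpha:Y\to\R$ be smooth and $1$-Lipschitz, let $O_\alpha$ be open, and let $\eta_\alpha$ be a tolerance on $O_\alpha$. Assume that the fields
$$s_j(x,v)=\sup\{|Df_\alpha(x)v|:\alpha\in I_j,\ x\in O_\alpha\}$$
form a negligible sequence. Then there are $11$-Lipschitz functions $\tilde f_\alpha$ on $Y$, with $\tilde f_\alpha=f_\alpha$ off $O_\alpha$ and $|\tilde f_\alpha-f_\alpha|\le\eta_\alpha$ on $O_\alpha$, so that
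\begin{equation}\label{E:7.1}
\lim_{j\to\infty}\sup\{\Lip(\tilde f_\alpha,x):\alpha\in I_j,\ x\in O_\alpha\}=0\quad\text{for every }x\in U.
\end{equation}
\end{prop}

\begin{proof}
We describe one step of an iteration. It only uses that $f_\alpha$ is smooth on $O_\alpha$, that $\|Df_\alpha\|\le1$ there, and that $(s_j)$ is negligible. Put $\tilde q=\max(q,\limsup_js_j)$ and
$$W_j=\big\{x\in U:s_j(x,v)\le\tfrac14\|v\|+j\tilde q(x,v)\text{ for all }v\in Y\big\}.$$
Here it suffices to let $v$ range over a countable dense set. By lower semicontinuity the sets $\{x:s_j(x,v)>a\}$ are open in $U$, and the sets $\{x:\tilde q(x,v)<a\}$ are $F_\sigma$. Hence $W_j$ is a $G_\delta$-set.

Each $x\in U$ lies in all but finitely many $W_j$. Otherwise there are, for infinitely many $j$, unit vectors $v_j$ with $s_j(x,v_j)>\frac14$ and $\tilde q(x,v_j)\le1/j$. By \eqref{E:5.3} a subsequence of them converges to some $v$. Then $\tilde q(x,v)=0$ while $\limsup_js_j(x,v)\ge\frac14$, which is impossible.

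For every curve $\gamma$ we have $\tilde q(\gamma,\gamma')=0$ almost everywhere on $\gamma^{-1}(U)$. Let $\alpha\in I_j$ and let $B\subset O_\alpha$ be a ball. Then Proposition \ref{P:Gdelta} applies to $W_j\cap B$ and a $1$-Lipschitz extension of $f_\alpha|_B$. Thus $f_\alpha$ is $(\frac14\|\cdot\|,2)$-reducible on $W_j\cap O_\alpha$. We apply Proposition \ref{P:aver} to an enumeration of $\bigcup I_j$, with any tolerances, and obtain corrections $(g_\alpha,G_\alpha)$ with the following properties.
\begin{enumerate}
\item[(a)] $g_\alpha$ is $5$-Lipschitz and vanishes off $O_\alpha$.
\item[(b)] For each $x\in U$ and all large $j$, if $\alpha\in I_j$ and $x\in O_\alpha$, then $x\in G_\alpha$.
\item[(c)] The functions $2(f_\alpha-g_\alpha)$ on the sets $G_\alpha$ satisfy again the three assumptions of this step.
\end{enumerate}

Iterating and rescaling, we obtain open sets $O_\alpha\supset G_\alpha^1\supset G_\alpha^2\supset\cdots$ and functions $g_\alpha^i$ which vanish off $O_\alpha$, so that $\Lip(g_\alpha^i)\le10\cdot2^{-i}$, $|g_\alpha^i|\le2^{-i}\eta_\alpha$, and
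$$\|D(f_\alpha-g_\alpha^1-\dots-g_\alpha^i)\|\le2^{-i}\quad\text{on }G_\alpha^i.$$
For each $i$, (b) holds with $G_\alpha^i$ in place of $G_\alpha$. The function $\tilde f_\alpha=f_\alpha-\sum_ig_\alpha^i$ is $11$-Lipschitz, and $\Lip(\tilde f_\alpha,x)\le11\cdot2^{-i}$ for $x\in G_\alpha^i$. This gives \eqref{E:7.1}.
\end{proof}

\section{Conclusion of the proof of Theorems A and C}\label{S:8}

Admissibility is preserved by dilations, and by the translation by $(0,0,(2^{-N})_N)$. So we may assume that $U$ was given with
\begin{equation}\label{E:8.1}
\diam U\le2^{-20}\quad\text{and}\quad h_N(x)\ge2^{-N}\text{ for all }x\in U\text{ and }N\in\N.
\end{equation}
The index $j$ now ranges over the integers $j\ge20$. We put
$$r_j=2^{-j},\qquad c_i=\frac12\Big(\frac\kappa{10}\Big)^{k-i}\ \ (0\le i\le k),\qquad\delta=\frac1{20C},\qquad\vp=\frac{\delta c_0}{100}.$$
The map $h$ will be one component of our embedding. Therefore we reserve the word \emph{pair} for couples $(x,y)$ of distinct points of $U$ with $\|h(x-y)\|\le\vp\|x-y\|$. The \emph{length} of a pair is $d=\|y-x\|$, and its \emph{direction} is $v=(y-x)/d$.

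\subsection{Sorting the pairs}
Let $\sigma=(m_1,\dots,m_i)$, where $1\le i<k$ and $0=m_0<m_1<\dots<m_i$. For $l\ge0$ put
\begin{gather*}
U_\sigma^-=\bigcup_{a=1}^iU(m_{a-1},m_a-1),\qquad b_\sigma(x)=\min\big(1,\dist(x,U_\sigma^-)\big),\\
A_{\sigma,l}=\Big\{x\in\bigcap_{a=1}^iU(m_{a-1},m_a):2^{-l-1}\le b_\sigma(x)\le2^{-l}\Big\}.
\end{gather*}
These sets are closed, and $x\in\bigcup_lA_{\sigma,l}$ if and only if $\sigma$ is an initial segment of $\sigma(x)$. We assign distinct indices $j$ to the couples $(\sigma,l)$, in such a way that $j\ge m_i$ and $2\sqrt{r_j}<2^{-l-2}$, and we write $A_j=A_{\sigma,l}$. For all other $j$ let $A_j=\emptyset$. Each point of $U$ lies in only finitely many $A_j$.

If $j$ is assigned to $(\sigma,l)$, we say that a pair $(x,y)$ is \emph{attached to $j$} if
$$d\le r_j,\quad\dist(x,A_j)\le\sqrt d,\quad\|P_{m_{i-1}}v\|\le c_{i-1}\quad\text{and}\quad\|P_{m_i}v\|>c_i.$$
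A pair is \emph{free} if it is attached to no index. Let $\Gamma_j$ consist of the pairs attached to $j$ and of the free pairs with $r_j/2<d\le r_j$. Every pair lies in some $\Gamma_j$. Put
$$\Gamma_{j,N}=\{(x,y)\in\Gamma_j:\|R_Nh(x)\|\le\delta r_j\}.$$
By \eqref{E:8.1} this set is empty unless $N\ge j$, and we only consider such $N$.

Choose $L=L(j,N)\ge j$ with $\|R_Lz\|\le r_j/20$ for $z\in K_N$. For $(x,y)\in\Gamma_{j,N}$, \eqref{E:A2} gives $\dist(x,K_N)\le r_j/20$ and $\dist(y,K_N)\le r_j/10$. Thus $\|R_L(y-x)\|\le r_j/4$, and we obtain
\begin{equation}\label{E:8.2}
\|P_Lv\|\ge\begin{cases}c_k&\text{if the pair is free,}\\c_i&\text{if the pair is attached to $j$.}\end{cases}
\end{equation}
By compactness there is a finite family of pairs $(x_\alpha,y_\alpha)\in\Gamma_{j,N}$, $\alpha\in I_{j,N}$, with directions $v_\alpha$, so that every $(x,y)\in\Gamma_{j,N}$ has a \emph{representative} $\alpha\in I_{j,N}$, meaning that
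$$\|x-x_\alpha\|\le r_j\quad\text{and}\quad\|P_L(v-v_\alpha)\|\le c_0/2.$$
We take the sets $I_{j,N}$ disjoint, and put $I_j=\bigcup_NI_{j,N}$. For $\alpha\in I_{j,N}$ let
$$w_\alpha=P_Lv_\alpha\quad\text{and}\quad B_\alpha=B\big(x_\alpha,\sqrt{r_j}/4\big).$$

\begin{lem}\label{L:trans}
Let $z\in U$. If $j$ is large enough, then $\|P_{m(z)}w_\alpha\|\le\frac\kappa{10}\|w_\alpha\|$ for all $\alpha\in I_j$ with $z\in B_\alpha$.
\end{lem}

\begin{proof}
Assume first that $(x_\alpha,y_\alpha)$ is free, of length $d$. Then $\|z-x_\alpha\|\le\sqrt d$. For each nonempty initial segment $\sigma=(m_1(z),\dots,m_i(z))$ of $\sigma(z)$ fix a set $A_{j_i}=A_{\sigma,l}$ containing $z$. Let $j$ exceed all $j_i$. Since the pair is not attached to $j_i$, the inequality $\|P_{m_{i-1}(z)}v_\alpha\|\le c_{i-1}$ implies $\|P_{m_i(z)}v_\alpha\|\le c_i$. By induction, $\|P_{m(z)}v_\alpha\|\le c_{k-1}=\frac\kappa{10}c_k$, and we conclude by \eqref{E:8.2}.

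Now let $(x_\alpha,y_\alpha)$ be attached to $j$, where $A_j=A_{\sigma,l}$ and $\sigma=(m_1,\dots,m_i)$. Then $\dist(z,A_j)\le2\sqrt{r_j}<2^{-l-2}$, and hence $2^{-l-2}<b_\sigma(z)<2^{1-l}$. In particular $z\notin U_\sigma^-$. We distinguish three cases.

If $\sigma$ is an initial segment of $\sigma(z)$, these inequalities leave only finitely many possibilities for $(\sigma,l)$, and thus for $j$.

Suppose that neither of $\sigma$ and $\sigma(z)$ is an initial segment of the other, and that they first differ at place $a$. Since $z\notin U(m_{a-1},m_a-1)$, we have $m_a<m_a(z)$. It follows that $A_j\subset U_{\sigma(z)}^-$. This closed set does not contain $z$, which again bounds $j$.

So for large $j$, $\sigma(z)$ is a proper initial segment of $\sigma$. Then $m(z)\le m_{i-1}$ and $\|P_{m(z)}v_\alpha\|\le c_{i-1}=\frac\kappa{10}c_i$, and we conclude by \eqref{E:8.2}.
\end{proof}

\subsection{The choice of the functionals}

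\begin{lem}\label{L:psi}
There are $\psi_\alpha\in B_{Y^*}$, with $\psi_\alpha=\psi_\alpha P_{L(j,N)}$ and $\psi_\alpha(w_\alpha)\ge c_0$ for $\alpha\in I_{j,N}$, so that for all $z\in U$ and $v\in Y$ with $q(z,v)=0$
$$\lim_{j\to\infty}\sup\{|\psi_\alpha(v)|:\alpha\in I_j,\ z\in B_\alpha\}=0.$$
\end{lem}

\begin{proof}
Let $\alpha\in I_{j,N}$, $L=L(j,N)$ and $t\in\N$. We say that $\psi\in B_{Y^*}$ has \emph{level $t$ for $\alpha$} if $\psi=\psi P_L$, $\psi(w_\alpha)\ge c_0$, and
$$|\psi(v)|\le\|R_tv\|+\sup_{n\ge t}q_n(z',v)+\|v\|/t\quad\text{for all }z'\in U\cap B_\alpha\text{ and }v\in Y.$$
Since $\|w_\alpha\|\ge c_1$, there are functionals of level $1$. Let $\psi_\alpha$ have the largest possible level $t\le j$. It suffices to show the following: given $z\in U$ and $t>m=m(z)$, if $j$ is large, then each $\alpha\in I_j$ with $z\in B_\alpha$ admits a functional of level $t$.

By \eqref{E:5.2} and compactness there is an $n_1$ with $\max_{t\le n\le n_1}q_n(z,u)\ge\frac\kappa2\|u\|$ for all $u\in(P_t-P_m)Y$. Let $j\ge n_1$ be so large that Lemma \ref{L:trans} applies, and that
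$$q_n(z,v)\le q_n(z',v)+\|v\|/t\quad\text{for }n\le n_1,\ v\in Y\text{ and }z'\in U\cap B(z,\sqrt{r_j}).$$
Put $w=w_\alpha/\|w_\alpha\|$. If $\|R_tw\|\ge\kappa/10$, we take $\psi=\psi_0R_tP_L$, where $\psi_0$ norms $R_tw$. Otherwise $u=(P_t-P_m)w$ satisfies $\|w-u\|\le\kappa/5$, and so for some $n\in[t,n_1]$
$$q_n(z,w)\ge\frac\kappa2\cdot\frac45-\frac\kappa5=\frac\kappa5.$$
By the Hahn--Banach theorem there is a $\psi$ with $|\psi|\le q_n(z,\cdot)$ and $\psi(w)\ge\kappa/5$. Since $n\le L$, we have $\psi=\psi P_L$. In both cases $\psi(w_\alpha)\ge\frac\kappa{10}c_1=c_0$, and $\psi$ has level $t$.
\end{proof}

For $\alpha\in I_{j,N}$ and $r=r_j$ let $f_\alpha$ be the mollification, with radius $r$, of
\begin{equation}\label{E:8.3}
y\mapsto\min\big\{4r+\psi_\alpha(y-x_\alpha),\ 10r-\|R_Nh(y)\|,\ 10r-80\sqrt r\,\|y-x_\alpha\|\big\}.
\end{equation}
Since $N\ge j\ge20$, we have
$$|Df_\alpha(y)v|\le\max\big\{|\psi_\alpha(v)|,\ \|R_jv\|,\ 80\sqrt{r_j}\,\|v\|\big\}\le\|v\|.$$
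By Lemma \ref{L:psi}, and since $(q_n)$ is negligible, Proposition \ref{P:flat} applies with
$$O_\alpha=B_\alpha\setminus A_j\quad\text{and}\quad\eta_\alpha(y)=\vp\min\big(r_j,\dist(y,A_j)^2\big).$$
Let $\tilde f_\alpha$ be the resulting functions, and put $u_\alpha=\max(\tilde f_\alpha,0)$. As $\tilde f_\alpha$ differs from \eqref{E:8.3} by at most $2r_j$,
\begin{equation}\label{E:8.4}
0\le u_\alpha\le12r_j\quad\text{and}\quad\supp u_\alpha\subset B_\alpha\cap\{y:\|R_Nh(y)\|\le12r_j\}.
\end{equation}

Let $\alpha$ be a representative of $(x,y)\in\Gamma_{j,N}$. On the balls of radius $r_j$ around $x$ and $y$ the first expression in \eqref{E:8.3} is at most $7r_j$, and the other two are at least $7r_j$. So $f_\alpha$ agrees with the first expression at $x$ and $y$, and is at least $2r_j$ there. Moreover $\psi_\alpha(v)\ge c_0/2$. We also have $\eta_\alpha(x)+\eta_\alpha(y)\le5\vp d$, because either $r_j<2d$, or $\dist(x,A_j)\le\sqrt d$ and $\dist(y,A_j)\le2\sqrt d$. Therefore
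\begin{equation}\label{E:8.5}
u_\alpha(y)-u_\alpha(x)\ge(c_0/2-5\vp)d\ge c_0d/4.
\end{equation}

\subsection{The embedding}
Put
$$\cE_j=\Big(\bigoplus_{N\ge j}\ell_\infty(I_{j,N})\Big)_{\ell_2}\quad\text{and}\quad\cE=\Big(\bigoplus_j\cE_j\Big)_{c_0}.$$
For $x\in U$ and $\alpha\in I_{j,N}$ we define
$$\theta_{j,N}(x)=\min\big(1,h_N(x)/r_j\big)\quad\text{and}\quad F_\alpha(x)=\theta_{j,N}(x)u_\alpha(x).$$
Let $F^j=(F_\alpha)_{\alpha\in I_j}$ and $F=(F^j)_j$.

\begin{lem}\label{L:bilip}
$F$ maps $U$ into $\cE$, and $(h,F):U\to\ell_2\oplus\cE$ is a bi-Lipschitz embedding.
\end{lem}

\begin{proof}
Let $N_j(x)$ be the least $N\ge j$ with $\|R_Nh(x)\|\le12r_j$. Then
\begin{equation}\label{E:8.6}
\sum_{N\ge N_j(x)}\theta_{j,N}(x)^2\le1+12^2\le13^2.
\end{equation}
If $\alpha\in I_{j,N}$ and $x\in\supp u_\alpha$, then $N\ge N_j(x)$ by \eqref{E:8.4}. Hence
\begin{equation}\label{E:8.7}
\|F^j(x)\|\le156r_j,
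\end{equation}
and $F(x)\in\cE$. For all $x,y\in U$ and $\alpha\in I_{j,N}$, \eqref{E:8.4} also gives
\begin{equation}\label{E:8.8}
\big|F_\alpha(y)-F_\alpha(x)-\theta_{j,N}(x)\big(u_\alpha(y)-u_\alpha(x)\big)\big|\le12|h_N(y-x)|.
\end{equation}
We use this inequality if $u_\alpha(x)>0$, and use it with $x$ and $y$ interchanged if $u_\alpha(y)>0$. Together with \eqref{E:8.6} it yields $\Lip(F^j)\le2\cdot11\cdot13+12$.

The lower estimate has to be checked only on pairs. Let $(x,y)\in\Gamma_j$, and let $N_0$ be the least $N$ with $\|R_Nh(x)\|\le\delta r_j$. Then $(x,y)\in\Gamma_{j,N}$ for all $N\ge N_0$. By the minimality of $N_0$ we have $\sum_{N\ge N_0}\theta_{j,N}(x)^2\ge\delta^2$. Choosing a representative for each $N\ge N_0$, we deduce from \eqref{E:8.5} and \eqref{E:8.8} that
$$\|F^j(y)-F^j(x)\|\ge(\delta c_0/4-12\vp)d\ge\vp d.\qedhere$$
\end{proof}

\begin{lem}\label{L:wc}
The set $\Delta=\big\{(F(y)-F(x))/\|y-x\|:x,y\in U,\ x\ne y\big\}$ is relatively weakly compact in $\cE$.
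\end{lem}

\begin{proof}
The spaces $\cE_j$ are reflexive, so $\cE^{**}$ is their $\ell_\infty$-sum. Let $\xi=(\xi^j)\in\cE^{**}$ be the weak$^*$ limit of the difference quotients along an ultrafilter on the set of couples $(x,y)$. We have to show that $\|\xi^j\|\to0$. If $\lim\|y-x\|>0$, this follows from \eqref{E:8.7}. So we may assume that $\lim\|y-x\|=0$, and also that $\xi^j\ne0$ for infinitely many $j$.

If $\xi_\alpha\ne0$, then by \eqref{E:8.4} the ultrafilter contains the set of couples with $x\in B_\alpha$ or $y\in B_\alpha$. This happens for balls $B_\alpha$ of arbitrarily small radius. Since $U$ is complete, $x$ and $y$ converge along the ultrafilter to a point $z\in U$. Let $w\in\ell_2$ be the weak limit of $h(y-x)/\|y-x\|$.

Let $j$ be so large that $z\notin A_j$, and let $\alpha\in I_{j,N}$. If $z\notin\supp u_\alpha$, then $\xi_\alpha=0$. Otherwise $z\in O_\alpha$ and $N\ge N_j(z)$, and \eqref{E:8.8} yields
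$$|\xi_\alpha|\le\theta_{j,N}(z)\Lip(\tilde f_\alpha,z)+12|w(N)|.$$
By \eqref{E:8.6},
$$\|\xi^j\|\le13\sup\{\Lip(\tilde f_\alpha,z):\alpha\in I_j,\ z\in O_\alpha\}+12\|R_{j-1}w\|,$$
and this tends to $0$ by \eqref{E:7.1}.
\end{proof}

\begin{proof}[Proof of Theorem C]
According to \cite{DFJP}, for every relatively weakly compact subset $\Delta$ of a Banach space $\cE$ there are a reflexive space $Z_0$ and a bounded injective operator $J:Z_0\to\cE$ with $\Delta\subset J(B_{Z_0})$. We apply this to the set of Lemma \ref{L:wc}, and fix $x_0\in U$. The map $x\mapsto J^{-1}(F(x)-F(x_0))$ is well defined and $1$-Lipschitz. By Lemma \ref{L:bilip} and the boundedness of $J$, it forms together with $h$ a bi-Lipschitz embedding of $U$ into $\ell_2\oplus Z_0$. The closed linear span of the image is separable and reflexive.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $D\in\N$. By Theorem C the set $U_{D^2}$ of Proposition \ref{P:univ} embeds into a separable reflexive space $Z_D$. So there is a $D_1$ for which every bounded metric space satisfying the assumption of Theorem A embeds into $Z_D$ with distortion at most $D_1$. Put
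$$Z=\R\oplus_2\Big(\bigoplus_{D\in\N}\ell_2(\mathbb Z,Z_D)\Big)_{\ell_2}.$$

For an arbitrary metric space $(M,d)$ satisfying the assumption we use the usual gluing over annuli (cf.\ \cite{Ba}). Fix $o\in M$ and write $|x|=d(x,o)$. For $n\in\mathbb Z$ choose $f_n:\{x:|x|\le2^{n+3}\}\to Z_D$ with $f_n(o)=0$ and $d(x,y)\le\|f_n(x)-f_n(y)\|\le D_1d(x,y)$. Let $\chi:\R\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[1,4]$ and to $0$ outside of $(\frac12,8)$. Define
$$f(x)=\big(|x|,(\chi(2^{-n}|x|)f_n(x))_{n\in\mathbb Z}\big)\in Z,$$
where a term is $0$ if $f_n(x)$ is not defined. Each coordinate is $17D_1$-Lipschitz, and at each point at most four of the factors $\chi(2^{-n}|x|)$ are nonzero. So $\Lip(f)\le51D_1$. Let $|x|\le|y|$. If $|y|\ge2|x|$, then $|y|-|x|\ge d(x,y)/3$. Otherwise $|x|$ and $|y|$ lie in a common interval $[2^n,2^{n+2}]$, and the $n$-th coordinate gives $\|f(x)-f(y)\|\ge d(x,y)$. Thus we can take $D'=153D_1$.
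\end{proof}

\section{Final comments and open questions}\label{S:9}

Neither of the two assumptions in Theorem A can be omitted, since a separable Banach space which embeds bi-Lipschitzly into a reflexive space is itself reflexive (see \cite[Chapter 7]{BL}). We compared the two embeddings in two places. Proposition \ref{P:H} controls the non compactness at a fixed scale, and Proposition \ref{P:tan} controls the tangent directions.

Theorem B also explains the form of the known metric characterizations of reflexivity. The second metric in \cite{MS}, and the restriction to prescribed pairs in \cite{Os1}, cannot be avoided by a better choice of metric spaces.

The third problem of \cite{MS}, which concerns spaces with separable bidual, is not addressed here. Our proof also leaves the following questions open.

\begin{probs}
\begin{enumerate}
\item[a)] Does Theorem A hold with the classical James space in place of $V$?
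\item[b)] How small can $\max(\Sz(Z),\Sz(Z^*))$ be for a space $Z$ as in Theorem A? In particular, can one take $Z=(\bigoplus_n\ell_\infty^n)_{\ell_2}$?
\end{enumerate}
\end{probs}

\begin{thebibliography}{AGPP}

\bibitem[ACP]{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, Eur. Math. Soc., Z\"urich, 2005, 3--22.

\bibitem[AGPP]{AGPP} R. J. Aliaga, C. Gartland, C. Petitjean and A. Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. 375 (2022), 3529--3567.

\bibitem[Bat]{Bate} D. Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. 224 (2020), 1--65.

\bibitem[Bau]{Ba} F. Baudier, \emph{Metrical characterization of super-reflexivity and linear type of Banach spaces}, Arch. Math. 89 (2007), 419--429.

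\bibitem[BKL]{BKL} F. Baudier, N. J. Kalton and G. Lancien, \emph{A new metric invariant for Banach spaces}, Studia Math. 199 (2010), 73--94.

\bibitem[BL]{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric Nonlinear Functional Analysis, Vol. 1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem[BLP]{BLP} E. Basset, G. Lancien and A. Proch\'azka, \emph{On metric characterizations of tree and fragmentability indices of Banach spaces}, arXiv:2605.28311.

\bibitem[Bo]{Bo} J. Bourgain, \emph{The metrical interpretation of superreflexivity in Banach spaces}, Israel J. Math. 56 (1986), 222--230.

\bibitem[DES]{DES} G. C. David, S. Eriksson-Bique and R. Schul, \emph{Coarse and pointwise tangent fields}, arXiv:2508.04653.

\bibitem[DFJP]{DFJP} W. J. Davis, T. Figiel, W. B. Johnson and A. Pe\l czy\'nski, \emph{Factoring weakly compact operators}, J. Funct. Anal. 17 (1974), 311--327.

\bibitem[DM]{DM} M. Dymond and O. Maleva, \emph{A dichotomy of sets via typical differentiability}, arXiv:1909.03487.

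\bibitem[JS]{JS} W. B. Johnson and G. Schechtman, \emph{Diamond graphs and super-reflexivity}, J. Topol. Anal. 1 (2009), 177--189.

\bibitem[Ka]{Ka} N. J. Kalton, \emph{Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. 58 (2007), 393--414.

\bibitem[MS]{MS} P. Motakis and Th. Schlumprecht, \emph{A metric interpretation of reflexivity for Banach spaces}, Duke Math. J. 166 (2017), 3001--3084.

\bibitem[Os1]{Os1} M. I. Ostrovskii, \emph{On metric characterizations of the Radon--Nikod\'ym and related properties of Banach spaces}, J. Topol. Anal. 6 (2014), 441--464.

\bibitem[Os2]{Os2} M. I. Ostrovskii, \emph{Metric characterizations of some classes of Banach spaces}, arXiv:1411.3366.

\bibitem[Pr]{Pr} A. Proch\'azka, \emph{Linear properties of Banach spaces and low distortion embeddings of metric graphs}, preprint, 2016.

\bibitem[PX]{PX} G. Pisier and Q. Xu, \emph{Random series in the real interpolation spaces between the spaces $v_p$}, Geometrical Aspects of Functional Analysis (1985/86), Lecture Notes in Math. 1267, Springer, 1987, 185--209.

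\bibitem[Ra]{Ra} Y. Raynaud, \emph{Espaces de Banach superstables, distances stables et hom\'eomorphismes uniformes}, Israel J. Math. 44 (1983), 33--52.

\bibitem[Ri]{Ri} M. Ribe, \emph{Existence of separable uniformly homeomorphic nonisomorphic Banach spaces}, Israel J. Math. 48 (1984), 139--147.

\end{thebibliography}

\end{document}
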